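\documentclass[11pt, oneside]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb}
\usepackage{theorem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}
\theoremheaderfont{\normalfont\bfseries}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theorembodyfont{\upshape}
{\theoremstyle{break}
\newtheorem{remark}{Remark}
}
\newcommand{\qed}{\nopagebreak\par\hspace*{\fill}$\square$\par\vskip2mm}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}

\title{A Lagrange theorem for finite flat group schemes\\ over an arbitrary base ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\sloppy

\begin{abstract}
Let $G$ be a finite locally free group scheme of order $n$ over a commutative ring, and let $\rad(n)$ be the product of the primes dividing $n$. We show that $G$ is killed by $n^2/\rad(n)$, and that this is best possible for every cube-free $n$. Grothendieck asked whether $n$ itself suffices. It does over a field \cite{SGA3}, and by a theorem of Deligne it does if $G$ is commutative \cite{TO}, but a counterexample of order $4$ was announced in 2026 \cite{Mathew}. As in \cite{vdK}, the proof uses an integral to bound torsion uniformly.
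\end{abstract}

\section{Introduction}

If $g$ is a $k$-point of an affine group scheme over $k$, let $\fa(g)\subseteq k$ be the ideal defined by the equation $g=1$. Our upper bound rests on the following estimate for the torsion of $\fa(g^n)$.

\begin{theorem}\label{torsion}
Let $G$ be a finite locally free group scheme of order $n$ over a commutative ring $k$, and let $g\in G(k)$. If $l$, $m$ are positive integers with $lm=n/\rad(n)$, then
\[ l\,\fa(g^n)^m=0. \]
\end{theorem}

\begin{remark}
The case $m=1$ says that $n/\rad(n)$ annihilates the obstruction to Lagrange's theorem. For squarefree $n$ we recover the known fact that $g^n=1$; see \cite{TO} for prime order.
\end{remark}

\begin{theorem}[Lagrange theorem over an arbitrary base ring]\label{main}
Every finite locally free group scheme of order $n$ is killed by $n^2/\rad(n)$. In particular it is killed by the square of its order.
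\end{theorem}

\begin{theorem}\label{example}
For every prime $p$ there is a finite local ring $k$ and a finite free group scheme of order $p^2$ over $k$ that is not killed by $p^2$.
\end{theorem}

Let $e(n)$ be the least positive integer that kills all finite locally free group schemes of order $n$, over all rings. Together the two theorems give

\begin{corollary}\label{exact}
If $n$ is cube-free, then $e(n)=n^2/\rad(n)$. For instance $e(p^2)=p^3$.
\end{corollary}

When the characteristic of the base is fixed, the bound drops to $O(n\log n)$.

\begin{theorem}\label{charp}
Let $p$ be a prime and suppose that $p^tk=0$ with $t\geq1$. Let $c\geq0$ be an integer with $p^c\geq v_p(n)$. Then $np^{c+t-1}$ kills every finite locally free group scheme of order $n$ over $k$.
\end{theorem}

\begin{remark}
Grothendieck's question is in \cite[VIII, 7.3.1]{SGA3}; see also \cite{TO} and \cite[3.8]{Tate}. The answer is yes over a field \cite[VII$_{\mathrm A}$, 8.5]{SGA3}, hence over a reduced ring. It is yes for commutative group schemes by Deligne \cite[\S1]{TO}. Schoof \cite{Schoof} proved it over artinian local rings with residue characteristic $p$ whose maximal ideal satisfies $\fm^p=p\fm=0$. Torti \cite{Torti} treated the deformations of a particular family of noncommutative group schemes.
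\end{remark}

\begin{remark}
The case $p=2$ of Theorem~\ref{example} is not new. In 2026 Mathew \cite{Mathew} made public a group scheme of order $4$, found with the help of AI systems, that is killed by $8$ but not by $4$. Our examples are modelled on that one. From it we take the idea of working inside a two-dimensional group of affine transformations, where a power map is multiplication by a geometric sum. The verification below is independent of \cite{Mathew}.
\end{remark}

\begin{remark}
The mere existence of $e(n)$ follows from the case of a reduced base and Cartier's theorem, because the Hopf algebra structures on a free module of rank $n$ form a scheme of finite type over $\mathbb Z$. That argument gives no estimate. We know of no earlier proof that a fixed power of the order always suffices.
\end{remark}

\section{Discussion}

In \cite{vdK} van der Kallen uses an invariant measure on $G$, whose total mass is a positive integer, to annihilate all higher cohomology of $G$. This bound on torsion is what extends the Friedlander--Suslin theorem to a noetherian base ring. We apply the same idea to a nonabelian problem, using an integral on the dual side, namely the character of the regular representation. Its invariance bounds the torsion of each coefficient in the Cayley--Hamilton relation for $g$, and this leads to Theorem~\ref{torsion}. Apart from standard algebra, the only result we quote is the connected-\'etale sequence.

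Two questions are left open. If $n$ is divisible by a cube, we do not determine $e(n)$: we know that it is a multiple of $n$ and a divisor of $n^2/\rad(n)$. And our examples live over rings of characteristic $p^2$, so they do not decide Grothendieck's question for $\mathbb F_p$-algebras.

\section{Conventions}

Base rings are commutative. A group scheme $G$ over $k$ is \emph{killed by} $N$ if $g^N=1$ for every $k$-algebra $k'$ and every $g\in G(k')$. Our hypotheses are stable under base change, so in proving such a statement we may take $k'=k$. We write $v_p$ for the $p$-adic valuation.

Let $G$ be finite locally free over $k$. As in \cite{vdK}, the coordinate ring is $k[G]$ and its $k$-dual, the algebra of measures, is $M(G)$. We identify $g\in G(k)$ with the measure $f\mapsto f(g)$. This makes $G(k)$ a subgroup of the unit group of $M(G)$. A relation $\sum a_ig_i=0$ in $M(G)$ means that $\sum a_if(g_i)=0$ for all $f\in k[G]$.

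The ideal $\fa(g)$ is generated by the $f(g)-f(1)$ with $f\in k[G]$. For an ideal $\fb$ of $k$ we have
\[ \fa(g)\subseteq\fb\iff g=1\text{ in }G(k/\fb)\iff g-1\in\fb M(G). \]
Hence the formation of $\fa(g)$ commutes with base change, and $\fa(g)$ may be computed in any closed subgroup scheme containing $g$. It also follows that $\fa(g^{ij})\subseteq\fa(g^j)$, and that the elements $f(g)-f(h)$ generate $\fa(gh^{-1})$.

We use the connected-\'etale sequence in the following form \cite[3.7]{Tate}. If $k$ is artinian local, the identity component $G^0$ is a finite flat normal subgroup scheme, $G/G^0$ is finite \'etale, and the order of $G$ is the product of their orders. In residue characteristic zero $G^0$ is trivial. In residue characteristic $p$ its order is a power of $p$.

\section{Proofs}

\paragraph{Proof of Theorem~\ref{main} assuming Theorem~\ref{torsion}.}
Let $g\in G(k)$. Put $N=n/\rad(n)$ and $x=g^n-1$, so that $x\in\fa(g^n)M(G)$. In $M(G)$ we have
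\[ g^{nN}-1=\sum_{i=1}^N\binom Ni x^i. \]
Fix $i$ and let $m=\gcd(i,N)$. The identity $i\binom Ni=N\binom{N-1}{i-1}$ shows that $N/m$ divides $\binom Ni$. As $i\geq m$, we have $x^i\in\fa(g^n)^mM(G)$. So every term vanishes by Theorem~\ref{torsion}.
\qed

\paragraph{Proof of Theorem~\ref{torsion}.}
We begin with the integral. For $g\in G(k)$ let $\sigma_g$ be the algebra automorphism of $k[G]$ given by $(\sigma_gf)(y)=f(gy)$. Note that $\sigma_g^a=\sigma_{g^a}$.

\begin{lemma}\label{integral}
One has $\tr(\sigma_g)\,\fa(g)=0$.
\end{lemma}

Applied to the universal point, this says that the function $\chi:g\mapsto\tr(\sigma_g)$ satisfies $f\chi=f(1)\chi$ for all $f\in k[G]$. So $\chi$ is an integral in $k[G]$, with $\chi(1)=n$. Over a field this is familiar from the theory of Hopf algebras, cf.\ \cite{LR}.

\paragraph{Proof of Lemma.}
Write $\sigma=\sigma_g$ and let $k[G]$ act on itself by multiplication. For $u,w\in k[G]$ we have $\sigma\circ u=\sigma(u)\circ\sigma$, so
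\[ \tr(w\,\sigma(u)\circ\sigma)=\tr(w\circ\sigma\circ u)=\tr(wu\circ\sigma). \]
Thus the linear form $w\mapsto\tr(w\circ\sigma)$ vanishes on the ideal generated by the $\sigma(u)-u$. That ideal defines the subscheme of points $y$ of $G$ with $gy=y$. But for $y\in G(k')$ the equation $gy=y$ holds if and only if $g=1$ in $G(k')$. So the ideal is $\fa(g)k[G]$. Now take $w\in\fa(g)$.
\qed

Next we reduce to connected groups over artinian rings. We must show that a certain ideal is zero, and its formation commutes with base change. After localizing we may assume that $k[G]$ is free. The structure constants of $k[G]$ and the coordinates of $g$ then lie in a finitely generated subring, so we may assume $k$ noetherian. By Krull's intersection theorem we may further replace $k$ with $k/\fm^i$, where $\fm$ is a maximal ideal.

Let $n_1$ be the order of $G/G^0$. This group scheme becomes constant after a faithfully flat base change, so it is killed by $n_1$. Hence $h=g^{n_1}$ lies in $G^0(k)$. If $G^0$ is trivial, then $g^n=1$ and we are done. Otherwise $G^0$ has order $p^d$, with $d\geq1$ and $p$ the residue characteristic, and $g^n=h^{p^d}$. We will prove that
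\begin{equation}\label{local}
p^s\,\fa(h^{p^d})^{p^{d-1-s}}=0\qquad\text{for }0\leq s\leq d-1.
\end{equation}
This suffices. Indeed $p^{d-1}$ divides $lm$, so for $s=\min(v_p(l),d-1)$ we have $p^s\mid l$ and $m\geq p^{d-1-s}$.

We now replace $G$ with $G^0$ and $g$ with $h$. So in the next three lemmas $(k,\fm)$ is artinian local with residue characteristic $p$, and $G$ is connected of order $n=p^d$, with $d\geq1$. Write
\[ \fa_j=\fa(g^j),\qquad \det(1-z\sigma_g)=\sum_{j=0}^nc_jz^j. \]

\begin{lemma}\label{valuation}
If $i,j\geq1$ and $v_p(i)\leq v_p(j)$, then $\fa_j\subseteq\fa_i$.
\end{lemma}

\paragraph{Proof of Lemma.}
Since $\fa_{ri}\subseteq\fa_i$ for all $r\geq1$, it is enough to prove equality when $p\nmid r$. As $G$ is connected, $G(k/\fm)$ is trivial, so $g\equiv1$ modulo $\fm M(G)$. We have $g^{ri}-1=(g^i-1)u$ with $u=1+g^i+\dots+g^{(r-1)i}$. Now $u\equiv r$ modulo the nilpotent ideal $\fm M(G)$, so $u$ is a unit. Therefore $g^i-1\in\fa_{ri}M(G)$.
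\qed

\begin{lemma}\label{coefficients}
For $1\leq j\leq n$ one has $j\,c_j\,\fa_j=0$.
\end{lemma}

\paragraph{Proof of Lemma.}
We pass to Witt coordinates. There are unique $y_a\in k$ with
\[ \det(1-z\sigma_g)=\prod_{a\geq1}(1-y_az^a)\quad\text{in }k[[z]]. \]
Taking logarithmic derivatives gives
\[ \tr(\sigma_{g^a})=\sum_{b\mid a}b\,y_b^{a/b}. \]
We claim that $a\,y_a\,\fa_a=0$ for all $a$. The left hand side of the last formula annihilates $\fa_a$, by Lemma~\ref{integral}. If $b$ is a proper divisor of $a$, then $\fa_a\subseteq\fa_b$, so by induction $b\,y_b$ annihilates $\fa_a$. The remaining term is $a\,y_a$, and the claim follows.

The coefficient $c_j$ is a sum of terms $\pm y_{a_1}\cdots y_{a_r}$ with $a_1+\dots+a_r=j$. In each term some $a=a_i$ has $v_p(a)\leq v_p(j)$. Then $a$ divides $j$ in $k$, and $\fa_j\subseteq\fa_a$ by Lemma~\ref{valuation}. So $j\,y_a\,\fa_j=0$ by the claim.
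\qed

\begin{lemma}\label{product}
Let $0\leq s\leq d-1$ and put $q=p^{s+1}$. Then $p^s\,\fa_q\fa_{2q}\fa_{3q}\cdots\fa_n=0$.
\end{lemma}

\paragraph{Proof of Lemma.}
By Cayley--Hamilton $\sum_jc_j\sigma_g^{n-j}=0$. Apply this to a function and evaluate at $1\in G(k)$. We get
\begin{equation}\label{CH}
\sum_{j=0}^nc_j\,g^{n-j}=0\quad\text{in }M(G).
\end{equation}
Suppose that $q\nmid j$. Then $0<j<n$ and $v_p(n-j)=v_p(j)\leq s$. By Lemma~\ref{valuation} we have $g^{n-j}-1\in\fa_jM(G)$, so Lemma~\ref{coefficients} gives
\[ p^sc_j\,g^{n-j}=p^sc_j. \]
Multiply (\ref{CH}) by $p^s$ and make these substitutions. Only powers of $g^q$ remain, and $c_0=1$. So with $r=n/q$ there are $b_0,\dots,b_{r-1}\in k$ such that
\begin{equation}\label{thin}
p^s\Bigl(g^{n}+\sum_{i=0}^{r-1}b_i\,g^{iq}\Bigr)=0.
\end{equation}
Take any $f_0,\dots,f_{r-1}\in k[G]$. The function $\prod_{i=0}^{r-1}\bigl(f_i-f_i(g^{iq})\bigr)$ vanishes at $1,g^q,\dots,g^{(r-1)q}$. Evaluating the measure (\ref{thin}) on it yields
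\[ p^s\prod_{i=0}^{r-1}\bigl(f_i(g^n)-f_i(g^{iq})\bigr)=0. \]
As $f_i$ varies, the factor with index $i$ runs through generators of $\fa_{n-iq}$.
\qed

The product in Lemma~\ref{product} has $p^{d-1-s}$ ideals as factors. Each of them contains $\fa_n$, by Lemma~\ref{valuation}. This proves (\ref{local}) and hence Theorem~\ref{torsion}.
\qed

\begin{remark}
Lemma~\ref{coefficients} is what survives of Deligne's argument. If $G$ is commutative, the canonical element $u$ of the commutative ring $k[G]\otimes M(G)$ is a unit with $u^{-1}\circ\sigma_g\circ u=g\sigma_g$. Comparing characteristic polynomials over $M(G)$ gives $c_j\fa_j=0$, and the case $j=n$ is his theorem. Theorem~\ref{example} shows that in general the factor $j$ cannot be dropped.
\end{remark}

\paragraph{Proof of Theorem~\ref{charp}.}
First let $t=1$. We must show that $\fa(g^{np^c})=0$. Reduce as above to an artinian local $k$, still with $pk=0$, and put $h=g^{n_1}\in G^0(k)$. We may assume that $G^0$ has order $p^d$ with $1\leq d\leq v_p(n)$.

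In the $\mathbb F_p$-algebra $M(G^0)$ we have $(h-1)^{p^v}=h^{p^v}-1$. So Lemma~\ref{valuation} shows that $(h-1)^{p^v}\in\fa(h^j)M(G^0)$ whenever $v_p(j)=v$. Now Lemma~\ref{product} with $s=0$ gives
\[ (h-1)^E=0,\qquad\text{where }E=\sum_{j=p,2p,\dots,p^d}p^{v_p(j)}. \]
For $1\leq v\leq d$, at most $p^{d-v}$ of these $j$ have valuation $v$. Thus $E\leq dp^d\leq p^{c+d}$, and $g^{np^c}=h^{p^{c+d}}=1$.

For general $t$, the case $t=1$ over $k/pk$ shows that $g^{np^c}\in1+pM(G)$. If $i\geq1$, the $p$-th power of an element of $1+p^iM(G)$ lies in $1+p^{i+1}M(G)$. Apply this $t-1$ times.
\qed

\paragraph{Proof of Theorem~\ref{example}.}
We first construct the base ring. Let $V$ be the $\mathbb F_p$-vector space with basis $\alpha_1,\alpha_2,s_1,s_2$. Let $\beta$ be the symmetric bilinear form on $V$ with $\beta(s_i,\alpha_j)=\delta_{ij}$ and $\beta(s_i,s_j)=\beta(\alpha_i,\alpha_j)=0$. Make $k_0=\mathbb Z/p^2\oplus V$ into a commutative $\mathbb Z/p^2$-algebra by putting $vw=p\beta(v,w)\in\mathbb Z/p^2$ for $v,w\in V$. The product is associative, because any product of three elements of $V$ is zero. Put
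\[ k=k_0[a_1,a_2]/(a_1^p-\alpha_1,\ a_2^p-\alpha_2). \]
This is a finite local ring, free over $k_0$ on the $a_1^ia_2^j$ with $0\leq i,j<p$. With $J=(s_1,s_2)$ we have
\begin{equation}\label{relations}
s_ia_j^p=p\,\delta_{ij},\qquad p\in J,\qquad J^2=0,\qquad p\,a_2^{p-1}\neq0.
\end{equation}

For points $x=(x_1,x_2)$ and $y=(y_1,y_2)$ of the affine plane put
\[ \lambda(x)=1+a_1x_1+a_2x_2,\qquad x*y=x+\lambda(x)y. \]
Then $\lambda(x*y)=\lambda(x)\lambda(y)$. So $*$ is associative, with unit $0$. If $\lambda(x)$ is a unit, then $x$ has inverse $-\lambda(x)^{-1}x$.

Treating $a_1,a_2$ as indeterminates for the moment, define polynomials with integer coefficients by
\begin{align*}
pL(x)&=\lambda(x)^p-1-a_1^px_1^p-a_2^px_2^p,\\
pC_i(x,y)&=(x*y)_i^p-x_i^p-\lambda(x)^py_i^p.
\end{align*}
We have $\lambda(x*y)^p-1=(\lambda(x)^p-1)+\lambda(x)^p(\lambda(y)^p-1)$. Substitute this in the definition of $L(x*y)$ and divide by $p$, which is allowed over $\mathbb Z$. The result is
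\[ L(x*y)=L(x)+\lambda(x)^pL(y)-a_1^pC_1(x,y)-a_2^pC_2(x,y). \]
Now return to $k$ and put $F_i(x)=x_i^p+s_iL(x)$. By the first relation in (\ref{relations}) the terms involving $C_1$, $C_2$ cancel, and we find
\begin{equation}\label{cocycle}
F_i(x*y)=F_i(x)+\lambda(x)^pF_i(y),\qquad F_i(0)=0.
\end{equation}
Let $G$ be the spectrum of $k[G]=k[x_1,x_2]/(F_1,F_2)$. In $k[G]$ the $x_i$ are nilpotent, so $\lambda=\lambda(x)$ is a unit and $L=L(x)$ is nilpotent. By (\ref{cocycle}) the scheme $G$ contains $0$ and is closed under products and inverses. Thus it is a group scheme.

To find its order, let $k[T_1,T_2]$ act on $k[x_1,x_2]$ through $T_i\mapsto F_i$. The monomials $x_1^ix_2^j$ with $0\leq i,j<p$ define a module map
\[ k[T_1,T_2]^{\oplus p^2}\to k[x_1,x_2]. \]
It is an isomorphism modulo $J$, because $F_i\equiv x_i^p$. Both sides are free over $k$ and $J$ is nilpotent, so it is an isomorphism. Dividing out $T_1,T_2$, we see that these $p^2$ monomials form a $k$-basis of $k[G]$.

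Finally we compute the $p^2$-th power of the universal point $x$. It equals
\[ \Bigl(\sum_{i=0}^{p^2-1}\lambda^i\Bigr)x=\Bigl(\sum_{i=0}^{p-1}\lambda^{pi}\Bigr)\Bigl(\sum_{i=0}^{p-1}\lambda^i\Bigr)x. \]
In $k[G]$ we have $a_i^px_i^p=-a_i^ps_iL=-pL$, so $\lambda^p=1+pL-2pL=1-pL$. As $p^2=0$, the first factor on the right is $p\bigl(1-\binom p2L\bigr)$, which is $p$ times a unit. The second factor is congruent to $(\lambda-1)^{p-1}$ modulo $p$. So up to a unit the first coordinate of the $p^2$-th power of $x$ is
\[ p\,(a_1x_1+a_2x_2)^{p-1}x_1. \]
Expand this. The term with $x_1^p$ vanishes, because $x_1^p\in Jk[G]$ and $pJ=0$. The other terms are multiples of distinct basis monomials. The coefficient of $x_1x_2^{p-1}$ is $p\,a_2^{p-1}$, which is nonzero by (\ref{relations}).
\qed

\paragraph{Proof of Corollary~\ref{exact}.}
The integers that kill all group schemes of order $n$ form the ideal $e(n)\mathbb Z$. So $e(n)$ divides $n^2/\rad(n)$ by Theorem~\ref{main}. The constant cyclic group shows that $n$ divides $e(n)$. Suppose that $v_p(n)=2$. The group scheme of Theorem~\ref{example} is killed by $p^3$ and not by $p^2$. Its product with a constant group of order $n/p^2$ has order $n$, so $p^3$ divides $e(n)$. For cube-free $n$ these divisibilities force $e(n)=n^2/\rad(n)$.
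\qed

\begin{thebibliography}{9}

\bibitem{SGA3}
M. Demazure and A. Grothendieck (eds.), \emph{Sch\'emas en groupes} (SGA~3), Lecture Notes in Math. 151--153, Springer, 1970.

\bibitem{vdK}
W. van der Kallen, \emph{A Friedlander--Suslin theorem over a noetherian base ring}, arXiv preprint, December 2022.

\bibitem{LR}
R. G. Larson and D. E. Radford, \emph{Finite dimensional cosemisimple Hopf algebras in characteristic 0 are semisimple}, J. Algebra 117 (1988), 267--289.

\bibitem{Mathew}
A. Mathew, A finite free group scheme of order four that is not killed by four, Lean formalization contributed to Mathlib, 2026.

\bibitem{Schoof}
R. Schoof, \emph{Finite flat group schemes over local Artin rings}, Compositio Math. 128 (2001), 1--15.

\bibitem{Tate}
J. Tate, \emph{Finite flat group schemes}, in: Modular Forms and Fermat's Last Theorem, Springer, 1997, 121--154.

\bibitem{TO}
J. Tate and F. Oort, \emph{Group schemes of prime order}, Ann. Sci. \'Ecole Norm. Sup. (4) 3 (1970), 1--21.

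\bibitem{Torti}
E. Torti, \emph{Lagrange's theorem for a class of finite flat group schemes over local Artin rings}, arXiv preprint, 2024.

\end{thebibliography}
\end{document}
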